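# The integral and modulo ℓ cohomology of the Lubin–Tate tower

Claude

*Autonomous unpublished manuscript*

**Abstract.** — Boyer computed the $\overline{\mathbb Q}_\ell$-cohomology of the Lubin–Tate tower degree by degree. We determine it with integral and with mod $\ell$ coefficients, for every non-archimedean local field, every height and every prime $\ell\neq p$. The degenerate Whittaker modules of the cohomology complex are Koszul complexes on the Weil side. From this we obtain the integral cohomology as an explicit lattice in the rational one, and its isotypic components for all irreducible representations of the division algebra.

## Introduction

**0.1.** — Let $K$ be a non-archimedean local field of either characteristic, whose residue field has $q$ elements and characteristic $p$, and let $\ell\ne p$ be a prime. Write $G_d=GL_d(K)$, $D_d$ for the central division algebra of invariant $1/d$, and $W$ for the Weil group. The group $G_d\times D_d^\times\times W$ acts on the cohomology of the Lubin–Tate tower $\mathcal M_d$.

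The Jacquet–Langlands and Langlands correspondences attach to an irreducible $\overline{\mathbb Q}_\ell$-representation $\rho$ of $D_d^\times$ a factorization $d=sg$, a cuspidal representation $\pi$ of $G_g$, and an irreducible representation $\sigma$ of $W$ of dimension $g$. The main theorem of [B1], and of [B2] for $p$-adic fields, is
$$H_c^{d-1+i}(\mathcal M_d,\overline{\mathbb Q}_\ell)\otimes_{D_d^\times}\rho\;\simeq\;\Pi_i\otimes\sigma(-i)\qquad(0\le i<s),$$
with vanishing in the other degrees. The $\Pi_i$ are explicit elliptic representations.

Our aim is to prove this theorem without inverting $\ell$. Three difficulties appear when $\ell$ is not banal: $\Pi_i$ may contain many stable lattices, the functor $\otimes_{D_d^\times}\rho$ is not exact, and components with different values of $g$ are glued by congruences. Modulo $\ell$ the answer is as follows, a bar denoting reduction.

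**Theorem 1.** *Let $\bar\rho$ be an irreducible $\overline{\mathbb F}_\ell$-representation of $D_d^\times$, and let $\pi,s,\sigma$ be attached to a lift of $\bar\rho$. For $0\le i<s$,*
$$H^{d-1+i}\bigl(R\Gamma_c(\mathcal M_d,\overline{\mathbb F}_\ell)\otimes^{\mathbb L}_{D_d^\times}\bar\rho\bigr)\simeq\bar{\mathcal A}_i\otimes\bar\sigma(-i),$$
$$H_c^{d-1+i}(\mathcal M_d,\overline{\mathbb F}_\ell)\otimes_{D_d^\times}\bar\rho\simeq\bar{\mathcal A}'_i\otimes\bar\sigma(-i),$$
*and both groups vanish for other $i$. Here $\mathcal A_i\subset\Pi_i$ consists of the vectors whose degenerate Whittaker function of type $(d-ig,g,\dots,g)$ is integral. The sublattice $\mathcal A_i'$ is defined by one congruence modulo $1+q_\pi+\dots+q_\pi^{s-1}$, where $q_\pi$ is a power of $q$ attached to $\pi$.*

Theorem 3.3.1 gives the corresponding statement for every lattice in every irreducible $\rho$, and says exactly when torsion occurs.

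**0.2.** — The congruences are described through an exact functor $\mathbb W$, from representations of $D_d^\times$ to representations of $W$, which refines $\rho\mapsto\sigma$. Each subset $S\subset\{1,\dots,d-1\}$ defines a degenerate Whittaker functor $\mathrm{Wh}_S$. It also defines a Koszul complex $\mathrm{Kos}_S$ on representations of $W$. On the block of the trivial representation, this is the Koszul complex of the operators $\tau^{q^m-1}-1$ for $m\in S$, where $\tau$ generates the $\ell$-part of tame inertia.

**Theorem 2.** *For every representation $\rho$ of $D_d^\times$ killed by a power of $\ell$,*
$$\mathrm{Wh}_S\bigl(R\Gamma_c(\mathcal M_d)\otimes^{\mathbb L}_{D_d^\times}\rho\bigr)[d-1]\simeq\mathrm{Kos}_S(\mathbb W\rho).$$
*The integral cohomology of $\mathcal M_d/\varpi^{\mathbb Z}$ is torsion free. Inside the rational cohomology, it is the set of vectors whose normalized Whittaker functions of each type $S$ take values in the integral cohomology of $\mathrm{Kos}_S$.*

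Here $\varpi$ is a uniformizer of $K$. The normalization, given in 3.2.1, involves only the representations $\Pi_i$. The precise statements are 3.1.2 and 3.2.2.

**0.3.** — The closest earlier work is Boyer's. In [B3] he proves, by global means, that the integral cohomology is torsion free when $K$ is $p$-adic. In [B4] he proves a non-degeneracy property for the middle cohomology modulo $\ell$, which corresponds to the case $i=0$ of our Proposition 7.1.2. Both papers use the mirabolic subgroup. Lattices in the $\Pi_i$ are studied in [B5].

Dat described the integral cohomology on the supercuspidal blocks [D3], and studied the unipotent block when $q$ has order $d$ modulo $\ell$ [D4]. The bottom level of the Drinfeld tower is treated in [SS] and the tame level in [Wa]. To my knowledge, neither the lattices nor the mod $\ell$ isotypic components had been determined in general.

**0.4.** — We take Boyer's rational theorem as known, and do not use [B3]. The rest of the proof is local. It transposes to the Fargues–Fontaine curve Laumon's construction by successive Fourier transforms [La]. This transposition was proposed by Anschütz and Le Bras [AL], who constructed the Fourier transform and studied its first step. For bundles of degree one, each step turns out to be an exact equivalence of categories with any torsion coefficients. The Bernstein–Zelevinsky derivatives of the cohomology then become Galois cohomology groups of $\overline{\mathbb F}_q((x))$.

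**0.5.** — Sections 1 and 2 contain reminders and Section 3 the statements. Section 4 relates the Fourier transform to the mirabolic subgroup. Theorem 2 is proved in Sections 5 and 6, and Theorem 1 in Section 7.

## 1. Reminders on representations

Let $L$ be a finite extension of the completed maximal unramified extension of $\mathbb Q_\ell$, containing $\sqrt q$. Let $\Lambda$ be its ring of integers, $\lambda$ a uniformizer, $\Lambda_n=\Lambda/\lambda^n$ and $k=\Lambda_1=\overline{\mathbb F}_\ell$. We enlarge $L$ without comment, so that the irreducible representations at hand are defined and absolutely irreducible over $L$. Fix a nontrivial character $\psi:K\to\Lambda^\times$.

Representations are smooth. A *lattice* of $D_d^\times$ or $W$ is a representation which is free of finite rank over $\Lambda$ and has semisimple generic fibre. The torsion-free quotient of a $\Lambda$-module $X$ is written $X_{\rm tf}$.

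### 1.1. Whittaker functors

Let $P_d\subset G_d$ be the stabilizer of the first basis vector $\varepsilon_1$. The unipotent radical of $P_{m+1}$ is its first row, whose dual is identified with $K^m$ by $\psi$. A representation $V$ of $P_{m+1}$ is therefore the space of compactly supported sections of a $G_m$-equivariant sheaf on $K^m$ ([BZ], [V1, III.1]). Its stalk at $\varepsilon_1$ is a representation $\Phi V$ of $P_m$. Its stalk at $0$ is a representation $\Psi V$ of $G_m$.

A subset $S=\{m_1>\dots>m_r\}$ of $\{1,\dots,d-1\}$ cuts $d$ into *blocks* of sizes $d-m_1,\ m_1-m_2,\dots,m_r$. For a representation $V$ of $P_d$, let $\mathrm{Wh}_SV$ be its coinvariants under the upper unitriangular group for the character
$$u\mapsto\psi\Bigl(\sum_{m\notin S}u_{d-m,\,d-m+1}\Bigr),$$
and let $[v]_S$ be the class of $v$. Equivalently, for $m=d-1,\dots,1$ in turn, one applies $\Phi$ if $m\notin S$ and $\Psi(\cdot)|_{P_m}$ if $m\in S$. For $m\in S$ and $c\in K^\times$, the element $a_m(c)=\mathrm{diag}(1_{d-m},c^{-1}1_m)$ of $P_d$ acts on $\mathrm{Wh}_SV$.

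**1.1.1. Lemma.** —

*(a) The functors $\mathrm{Wh}_S$ are exact, and a representation of $P_d$ killed by all of them is zero.*

*(b) If $V$ is an admissible finitely generated $\Lambda[G_d]$-module, then $\mathrm{Wh}_SV$ is finitely generated over $\Lambda$.*

*(c) If $V$ is a $k[G_d]$-module of finite length, then $\dim\mathrm{Wh}_SV$ does not depend on the order of the blocks.*

*Proof.* Part (a) follows from the description by stalks. Part (b) combines the finiteness of Jacquet functors [D2] with that of the top derivative ([V1, III.1], [EH, §3.1]).

For (c), reduction modulo $\ell$ is surjective on Grothendieck groups [MS, §9], and it preserves $\dim \mathrm{Wh}_S$ by (b). So it suffices to treat a product of Zelevinsky segment representations in characteristic zero. By the Leibniz rule [BZ], [Z], the dimension counts the ways of assigning a set of segments to each block, subject to two conditions: each segment is used as many times as its length, and the cuspidal degrees assigned to a block add up to its size. This count is symmetric in the blocks. ∎

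The next lemma is the usual asymptotic expansion of Whittaker functions.

**1.1.2. Lemma.** — *Let $V$ be an $L[G_d]$-module of finite length, $m\in S$ and $T=S\setminus\{m\}$. There is a unique linear map $\kappa_m:\mathrm{Wh}_SV\to\mathrm{Wh}_TV$ such that, for every $v\in V$,*
$$[a_m(c)v]_T=\kappa_m[a_m(c)v]_S\quad\text{for }|c|\text{ small enough.}$$

*Proof.* On any compact subgroup, $a_m(c)$ conjugates the character of type $T$ into that of type $S$ once $c$ is small. Hence $[v]_S=0$ implies $[a_m(c)v]_T=0$ for small $c$.

Choose a linear section $x\mapsto\tilde x$ of $V\to\mathrm{Wh}_SV$, and put $E(c)x=[a_m(c)\tilde x]_T$. For fixed $c_0$ we get $E(cc_0)=E(c)a_m(c_0)$ for small $c$. Everything factors through a finitely generated quotient of $K^\times$, so $E(c)a_m(c)^{-1}$ is constant for small $c$. This constant has the required property and is the only possible $\kappa_m$. ∎

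### 1.2. Elliptic representations

Let $\pi$ be an irreducible cuspidal $L$-representation of $G_g$, let $d=sg$, and put $\nu=|\det|$. For $0\le i<s$, let $\Pi_i=\Pi_i(\pi,s)$ be the constituent of $\pi\times\pi\nu\times\dots\times\pi\nu^{s-1}$ with Zelevinsky multisegment $[0,i]+[i+1]+\dots+[s-1]$. Thus $\Pi_0$ is a generalized Steinberg representation and $\Pi_{s-1}$ a Speh representation. Put $\Pi_i=0$ for other $i$.

By [Z, §2], the minimal Jacquet module of $\Pi_i$ is the sum of the $\pi\nu^{j_1}\otimes\dots\otimes\pi\nu^{j_s}$ over the following words: a shuffle of $(0,1,\dots,i-1)$ with $(s-1,s-2,\dots,i+1)$, followed by $i$.

It follows that $\mathrm{Wh}_S\Pi_i=0$ unless $S\subset g\mathbb Z$. In that case, the generic constituents of the Jacquet module for $S$ correspond to the words which decrease on each block. Such a word is determined by the set $T\subset S$ of cuts immediately preceded by a letter $<i$. Every $T$ with $|T|=i$ occurs.

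The letters after the cut $m$ form an interval starting at
$$j_T(m)=\#\{m'\in T: m'\ge m\}.\tag{1}$$
The character by which the $a_m(c)$ act on the constituent determines $j_T(m)$, and is determined by it. So $\mathrm{Wh}_S\Pi_i$ is a direct sum of eigenlines with distinct characters $\chi_T$, indexed by the subsets $T\subset S$ with $|T|=i$.

Let $e_\pi$ be the number of unramified characters fixing $\pi$. We put
$$q_\pi=q^{e_\pi},\qquad [t]=\frac{q_\pi^t-1}{q_\pi-1},\qquad S_i=\{g,2g,\dots,ig\}.$$

### 1.3. Representations of the Weil group

Let $I^\ell$ be the kernel of the $\ell$-adic tame character of inertia. Let $\theta$ be an irreducible representation of $I^\ell$, let $W_\theta\subset W$ be its stabilizer, and put $g_\theta=[W:W_\theta]\dim\theta$. We have $W_\theta/I^\ell=\mathbb Z_\ell\rtimes\mathbb Z$, with generators $\tau,\phi$ such that $\phi\tau\phi^{-1}=\tau^{q_\theta}$, where $q_\theta$ is a power of $q$.

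By Clifford theory [CHT, §2.4.4], $\theta$ extends to a representation $\tilde\theta$ of $W_\theta$ over $\Lambda$. Every representation $\sigma$ of $W$ is then functorially a sum, over the orbits of the $\theta$,
$$\sigma=\bigoplus_\theta\mathrm{Ind}_{W_\theta}^W(\tilde\theta\otimes M_\theta),$$
where $M_\theta$ is an arbitrary representation of $\mathbb Z_\ell\rtimes\mathbb Z$. In particular $M_\theta$ is a module over $R=\Lambda[[\tau-1]]$. All operations on $\sigma$ involving $R$ are performed on the $M_\theta$.

For $m\ge1$ put
$$f_m=\tau^{\,q_\theta^{m/g_\theta}-1}-1\ \text{ if }g_\theta\mid m,\qquad f_m=1\ \text{ otherwise.}$$
Each ideal $f_mR$ is either $R$ or of the form $(\tau^{\ell^a}-1)$. These ideals are therefore stable under $\phi$ and totally ordered. Define a complex of representations of $W$, in degrees $0,\dots,|S|$, by
$$\mathrm{Kos}_S(\sigma)=\sigma\otimes_R\bigotimes_{m\in S}\bigl[R\to f_m^{-1}R\bigr].$$
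Write $e_m$ for the generator $f_m^{-1}$, and $e_T$ for the exterior product of the $e_m$ with $m\in T$. The complex is then $\bigwedge^\bullet\Lambda^S\otimes\sigma$, with differential $\sum f_me_m\wedge$.

Suppose $S\neq\emptyset$, and let $f$ generate the largest of the ideals $f_mR$ with $m\in S$. A change of basis gives an isomorphism of complexes of $R$-modules
$$\mathrm{Kos}_S(\sigma)\simeq[\sigma\xrightarrow{f}\sigma]\otimes{\textstyle\bigwedge^\bullet}\Lambda^{|S|-1},\tag{2}$$
where the second factor has zero differential.

Now let $\sigma$ be a lattice in an irreducible representation of dimension $g$. The eigenvalues of $\tau$ form a single orbit under $\zeta\mapsto\zeta^{q_\theta}$, of size $g/g_\theta$. So $f_m$ is zero on $\sigma$ if $g\mid m$, and invertible on $\sigma_L$ otherwise. Moreover $\phi f_m/f_m\equiv q_\theta \bmod f_m$. Therefore
$$H^i\mathrm{Kos}_S(\sigma)={\textstyle\bigwedge^i}\Lambda^S\otimes\sigma(-i)\ \text{ if }S\subset g\mathbb Z,\quad\text{and it is torsion otherwise.}\tag{3}$$
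The reduction $\sigma/\lambda$ is irreducible exactly when $g=g_\theta$. If $\sigma_L$ corresponds to $\pi$, counting its constituents under inertia gives $q_\theta^{g/g_\theta}=q_\pi$.

## 2. Reminders on the geometric data

### 2.1. The tower and its rational cohomology

We work with v-stacks over $\overline{\mathbb F}_q$ and with vector bundles on the Fargues–Fontaine curve, as in [FS]. Let $\mathcal B_m=[*/D_m^\times]$ be the stack of bundles $\mathcal E$ of type $\mathcal O(1/m)$. Let $\mathcal H_m$ be the stack of fibrewise injective maps $\mathcal T\to\mathcal E$, where $\mathcal T$ is of type $\mathcal O^m$. The cokernel of such a map defines a divisor of degree one. We get maps
$$\mathcal B_m\xleftarrow{\ b\ }\mathcal H_m\xrightarrow{\ h\ }[*/G_m]\times\mathrm{Div}^1 .$$

The Lubin–Tate tower at infinite level is the space of injections $\mathcal O^m\to\mathcal O(1/m)$ with a given divisor ([SW, Lecture 24], [FS, §IX.7]). This description fixes our conventions for the actions. For a representation $\rho$ of $D_m^\times$, put
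$$C_m(\rho)=R\Gamma_c(\mathcal M_m,\Lambda)\otimes^{\mathbb L}_{D_m^\times}\rho\,[m-1],\qquad H^i_m(\rho)=H^i(C_m(\rho)).$$
Over $\Lambda_n$ we have $C_m=Rh_!b^*[m-1]$. At finite level each component of the tower has finitely generated cohomology. Hence $H^i_m(\rho)$ is admissible for $G_m$ when $\rho$ is a lattice.

**2.1.1. Theorem** (Boyer [B1], [B2]; see [D1, §4.1] for compact supports). — *Let $\rho$ be an irreducible $L$-representation of $D_d^\times$ with $\mathrm{JL}(\rho)=\Pi_0(\pi,s)$. Put $\sigma_\rho=\mathrm{rec}(\pi)^\vee(\frac{1-d}2)$, where $\mathrm{rec}$ is the local Langlands correspondence. Then for all $i$,*
$$H^i_d(\rho)=H^{d-1+i}_c(\mathcal M_d,L)\otimes_{D_d^\times}\rho\simeq\Pi_i(\pi,s)\otimes\sigma_\rho(-i).$$

The map $\rho\mapsto\sigma_\rho$ is a bijection onto the irreducible representations of $W$ of dimension dividing $d$, and it respects integrality. Replacing $\sigma_\rho$ by $\sigma_\rho(1)$ replaces $\pi$ by $\pi\nu^{-1}$.

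### 2.2. The Fourier transform

In this subsection the coefficients are $\Lambda_n$. Let $\mathrm{pr}:\mathcal V_m\to\mathcal B_m$ classify the sections of $\mathcal E$, and let $\mathrm{pr}^\vee:\mathcal V_m^\vee\to\mathcal B_m$ classify the extensions of $\mathcal E$ by $\mathcal O$. Let $\iota,\iota^\vee$ be the zero sections, and $j,j^\vee$ the complementary open immersions.

Pulling back an extension along a section gives an extension of $\mathcal O$ by $\mathcal O$, that is, a $K$-torsor. With $\psi$, this defines a rank one local system $\mathcal L_\psi$ on $\mathcal V_m\times_{\mathcal B_m}\mathcal V_m^\vee$. We use the following facts.

**(F1)** We have $\mathcal V_m=[\mathrm{Spd}\,\overline{\mathbb F}_q[[x^{1/p^\infty}]]/D_m^\times]$. The geometric fibres of $\mathrm{pr}$ and $\mathrm{pr}^\vee$ are partially proper, and their compactly supported cohomology is $\Lambda_n[-2]$ [FS, §§II.2, II.3, V.2].

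**(F2)** The natural maps $R\mathrm{pr}_*\to\iota^*$ and $R\mathrm{pr}^\vee_*\to\iota^{\vee*}$ are isomorphisms [FS, Proposition V.4.2, and the remark and corollary following it].

**(F3)** Let $\mathcal F:D(\mathcal V_m^\vee)\to D(\mathcal V_m)$ be given by pullback, tensor product with $\mathcal L_\psi[1]$, and $!$-pushforward. Then $\mathcal F$ is an equivalence. Up to a twist by a character of $D_m^\times$, its inverse is the transform in the other direction with kernel $\mathcal L_\psi^{-1}[1]$ [AL, §3].

**(F4)** Replace $\mathcal E$ by a bundle of type $\mathcal O^m$. The stacks of sections and of extensions become $[K^m/G_m]$ and $[*/P_{m+1}]$. Up to a twist by a power of $|\det|$, the unshifted transform is the equivalence recalled in 1.1 [AL, §4].

## 3. Statements of the theorems

### 3.1. Whittaker modules

**3.1.1. Proposition.** — *There are exact fully faithful functors $\mathbb W$ from $\Lambda_n$-representations of $D_d^\times$ to $\Lambda_n$-representations of $W$, compatible as $n$ varies. Their essential image consists of the representations killed by $f_d$. They induce an equivalence from the lattices of $D_d^\times$ to the lattices of $W$ killed by $f_d$. If $\rho_L$ is irreducible, then $(\mathbb W\rho)_L\simeq\sigma_{\rho_L}$.*

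**3.1.2. Theorem.** — *For every $\Lambda_n$-representation $\rho$ of $D_d^\times$ and every $S$, there is a natural $W$-equivariant isomorphism*
$$\mathrm{Wh}_SC_d(\rho)\simeq\mathrm{Kos}_S(\mathbb W\rho).$$
*For every lattice $\rho$ there are natural isomorphisms $\mathrm{Wh}_SH^i_d(\rho)\simeq H^i\mathrm{Kos}_S(\mathbb W\rho)$.*

### 3.2. The integral cohomology

Fix $\Pi_i=\Pi_i(\pi,s)\neq0$. For $T\subset g\mathbb Z$ with $|T|=i$, the space $\mathrm{Wh}_T\Pi_i$ is a line. Choose a nonzero linear form $\xi_T$ on it. For $S\subset g\mathbb Z$ put
$$\Xi_S:\Pi_i\to{\textstyle\bigwedge^i}L^S,\qquad \Xi_S(v)=\sum_{T\subset S,\ |T|=i}\xi_T\bigl(\kappa_{S,T}[v]_S\bigr)\,e_T .$$
Here $\kappa_{S,T}$ is the composite of the $\kappa_m$ for $m\in S\setminus T$, say in increasing order. Put also
$$\omega_S=\sum_{m\in S}[m/g]\,e_m .$$

**3.2.1. Proposition-Definition.** — *Up to a common scalar, there is exactly one choice of the $\xi_T$ with the following property: for each $S\subset g\mathbb Z$ with $|S|=i+1$, the linear form $\omega_S\wedge\Xi_S$ factors through the projection onto the eigenline $\chi_{S\setminus\{\max S\}}$. We call this choice normalized.*

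Let $\rho$ be a lattice of $D_d^\times$ and let $\sigma=\mathbb W\rho$. Write $\sigma_L=\bigoplus_\pi\sigma[\pi]$ for the isotypic decomposition, indexed as in 2.1.1, and put
$$\mathsf H^i(\sigma)=\bigoplus_\pi\Pi_i(\pi,d/g)\otimes\sigma[\pi](-i).$$
Make a normalized choice for each $\pi$, and set $\Xi_S=0$ on the summands with $S\not\subset g\mathbb Z$. By (3) we obtain maps $\Xi_S:\mathsf H^i(\sigma)\to H^i\mathrm{Kos}_S(\sigma)_L$.

**3.2.2. Theorem.** — *There is an isomorphism of $G_d\times W$-modules, natural in the lattice $\rho$,*
$$H^i_d(\rho)_{\rm tf}\simeq\bigl\{v\in\mathsf H^i(\sigma)\ :\ \Xi_S(\gamma v)\in H^i\mathrm{Kos}_S(\sigma)_{\rm tf}\ \text{ for all }S\text{ and all }\gamma\in G_d\bigr\}.$$
*Let $U\subset D_d^\times$ be an open normal pro-$p$ subgroup, and take $\rho=\Lambda[D_d^\times/U\varpi^{\mathbb Z}]$. Then*
$$H^i_d(\rho)=H^{d-1+i}_c(\mathcal M_d/\varpi^{\mathbb Z},\Lambda)^U$$
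*is torsion free. By naturality, the formula describes it as a $G_d\times D_d^\times\times W$-module.*

### 3.3. Isotypic components

Suppose that $\pi$ is integral. Following the integral Whittaker models of [V2], put
$$\mathcal A_i=\{v\in\Pi_i:\ \xi_{S_i}[\gamma v]_{S_i}\in\Lambda\ \text{ for all }\gamma\in G_d\}.$$
For $i\le s-2$, let $\xi'$ be a linear form on $\Pi_i$ which factors through the projection of $\mathrm{Wh}_{S_{i+1}}\Pi_i$ onto the eigenline $\chi_{S_i}$. This is the eigenline of the word $(s-1,\dots,i+1,0,1,\dots,i)$. Scale $\xi'$ so that $\xi'(\mathcal A_i)=\Lambda$, and put
$$\mathcal A'_i=\{v\in\mathcal A_i:\ \xi'(\gamma v)\in[s]\Lambda\ \text{ for all }\gamma\in G_d\},\qquad\mathcal A'_{s-1}=\mathcal A_{s-1}.$$

**3.3.1. Theorem.** — *Let $\rho$ be any lattice in an irreducible representation of $D_d^\times$. Let $\pi,s,\theta$ be attached to it, and let $\sigma=\mathbb W\rho$. For all $i$:*

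1. *$H^i_d(\rho)_{\rm tf}\simeq\mathcal A_i\otimes\sigma(-i)$.*
2. *$\bigl(H_c^{d-1+i}(\mathcal M_d,\Lambda)\otimes_{D_d^\times}\rho\bigr)_{\rm tf}\simeq\mathcal A_i'\otimes\sigma(-i)$.*
3. *If $\rho/\lambda$ is irreducible, neither $H^i_d(\rho)$ nor $H_c^{d-1+i}(\mathcal M_d,\Lambda)\otimes_{D_d^\times}\rho$ has torsion. Otherwise $H^i_d(\rho)$ has nonzero torsion exactly for $1\le i\le d/g_\theta-1$.*

**3.3.2. Corollary.** — *Theorem 1 holds. Moreover, for $0\le i<s$, the reduction $\bar{\mathcal A}_i$ has irreducible socle.*

### 3.4. Scheme of the proof

Section 4 constructs $\mathbb W$ and writes $\mathrm{Wh}_SC_d$ as a composite of derived functors $J_m$. In Section 5, Boyer's theorem identifies the image of $\mathbb W$, and hence the $J_m$. This proves 3.1.1 and 3.1.2.

A lattice is determined by its Whittaker modules. For 3.2.2 it therefore remains to recognize the isomorphisms of 3.1.2 as the normalized maps $\Xi_S$, which is done in Section 6. Section 7 shows that for irreducible $\rho_L$ one or two subsets $S$ suffice.

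## 4. Restriction to the mirabolic subgroup

In this section the coefficients are $\Lambda_n$. All the constructions commute with restriction of scalars from $\Lambda_n$ to $\Lambda_{n+1}$.

### 4.1. A chain of equivalences

Let $Y_m\subset\mathcal V_m$ be the complement of the zero section. By (F1), it is the quotient of $\mathrm{Spa}\,\overline{\mathbb F}_q((x^{1/p^\infty}))$ by $D_m^\times$. Passing to a completed algebraic closure $\mathbf C$ of this field gives $Y_m=[\mathrm{Spa}\,\mathbf C/\Gamma_m]$, with an extension of locally profinite groups
$$1\to I_m\to\Gamma_m\to D_m^\times\to1 .$$
Here $I_m$ is the absolute Galois group of $\overline{\mathbb F}_q((x))$.

Thus $D^+(Y_m)$ is the bounded below derived category of representations of $\Gamma_m$. Pullback from $\mathcal B_m$ is inflation, and by (F2) we have $\iota^*Rj_*=R\Gamma(I_m,-)$. For $m=1$ we have $Y_1=\mathrm{Div}^1$ and $\Gamma_1=W$.

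**4.1.1. Lemma.** — *Taking the cokernel of the section identifies $Y_{m+1}$ with the complement of the zero section in $\mathcal V_m^\vee$.*

*Proof.* It suffices to argue on geometric points. A line subbundle of $\mathcal O(1/(m+1))$ has degree $\le0$, so a nonzero section is saturated. The quotient has positive slopes and degree one, hence is $\mathcal O(1/m)$. The extension is not split.

Conversely, let $\mathcal E$ be a nonsplit extension of $\mathcal O(1/m)$ by $\mathcal O$. A nonzero map from $\mathcal E$ to a stable bundle of slope $\le0$ is nonzero on $\mathcal O$. Its target is then $\mathcal O$, and it splits the extension. So there is no such map. Hence $\mathcal E$ has positive slopes and degree one, and $\mathcal E\simeq\mathcal O(1/(m+1))$. ∎

**4.1.2. Proposition.** — *The functor $F_m=j^*\mathcal Fj^\vee_!$ is a $t$-exact equivalence $D^+(Y_{m+1})\to D^+(Y_m)$, and $\mathcal Fj_!^\vee\simeq Rj_*F_m$.*

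*Proof.* By (F3), $\mathcal F^{-1}\iota_*$ is $\mathrm{pr}^{\vee*}$ up to a shift and a twist. Passing to right adjoints, $R\iota^!\mathcal F$ is $R\mathrm{pr}^\vee_*$ up to a shift and a twist. By (F2),
$$R\iota^!\mathcal FA=0\iff\iota^{\vee*}A=0 .$$
So $\mathcal F$ carries the essential image of $j_!^\vee$ onto that of $Rj_*$. This gives the formula, and shows that $F_m$ is an equivalence with inverse $j^{\vee*}\mathcal F^{-1}Rj_*$.

For $t$-exactness, it suffices to show that $F_m$ and its inverse both preserve $D^{\ge0}$. We use the following remark. Let $X$ be a geometric fibre of $\mathrm{pr}$ or $\mathrm{pr}^\vee$, with or without its origin. Then $H^0_c(X,\mathcal G)=0$ for every sheaf $\mathcal G$ which is constant on a v-cover. Indeed, the support of a section of $\mathcal G$ is open and closed. If it is proper, its characteristic function lies in $H^0_c(X,\Lambda_n)$, which is zero by (F1).

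Every sheaf on $Y_{m+1}$ is constant on a v-cover, and so is $\mathcal L_\psi$. Because of the shift by one in $\mathcal F$, the remark shows that $F_m$ preserves $D^{\ge0}$.

If $B$ is a sheaf on $Y_m$, there is an exact sequence
$$0\to\mathrm{pr}^*(B^{I_m})\to j_*B\to j_!(B/B^{I_m})\to0 .$$
Apply the remark to the two outer terms tensored with $\mathcal L_\psi^{-1}$. It shows that the inverse of $F_m$ preserves $D^{\ge0}$. ∎

From now on we identify each $D^+(Y_m)$ with $D^+(W)$ through $F_1\circ\dots\circ F_{m-1}$.

**4.1.3. Definition.** — Let $\mathbb W$ be inflation from $D_m^\times$ to $\Gamma_m$, followed by this identification. Let $\mathcal R_m$ be its essential image. Let $J_m$ be the endofunctor of $D^+(W)$ given by $R\Gamma(I_m,-)$ followed by inflation.

The functor $\mathbb W$ is exact and fully faithful, and $\mathcal R_m$ is stable under subquotients and direct sums. The functor $J_m$ is the right derived functor of "largest subobject lying in $\mathcal R_m$". It has a counit $J_m\to\mathrm{id}$.

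### 4.2. The derivatives of the cohomology

Let $\mathcal H_m^+$ classify a point $\mathcal T\to\mathcal E$ of $\mathcal H_m$ together with a section $t$ of $\mathcal T$. There are maps
$$\mathcal V_m\xleftarrow{\ \alpha\ }\mathcal H_m^+\xrightarrow{\ h^+\ }[K^m/G_m]\times\mathrm{Div}^1 ,$$
where $\alpha$ takes the image of $t$ in $\mathcal E$. Put $\mathsf T_m=Rh^+_!\alpha^*[m-1]$. By 1.1, its values are complexes of representations of $P_{m+1}\times W$.

On the open substack $\mathcal H'_m$ where $t\neq0$, these maps become
$$Y_m\xleftarrow{\ \alpha'\ }\mathcal H'_m\xrightarrow{\ h'\ }[*/P_m]\times\mathrm{Div}^1 .$$
Put $\mathsf R_m=Rh'_!\alpha'^*[m-1]$. Then $\mathsf R_1=\mathrm{id}$, and base change gives $\mathsf R_m(\mathbb W\rho)=C_m(\rho)|_{P_m}$. It also gives
$$\Phi\mathsf T_m=\mathsf R_mj^*,\qquad\Psi\mathsf T_m=C_m\iota^*,\qquad\mathsf T_m\mathrm{pr}^*=C_c^\infty(K^m)\otimes C_m .\tag{4}$$

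In the next proposition and its consequences we omit twists by powers of $|\det|$. They affect neither the subrepresentations nor the $W$-modules $\mathrm{Wh}_S$.

**4.2.1. Proposition.** — *For $A\in D^+(Y_{m+1})$, there is a natural isomorphism $\mathsf R_{m+1}(A)\simeq\mathsf T_m(Rj_*F_mA)$.*

*Proof.* Send a point $\mathcal O\to\tilde{\mathcal T}\to\tilde{\mathcal E}$ of $\mathcal H'_{m+1}$ to the injection
$$\mathcal T=\tilde{\mathcal T}/\mathcal O\longrightarrow\mathcal E=\tilde{\mathcal E}/\mathcal O,$$
together with the extension $\tilde{\mathcal E}$. This gives an isomorphism
$$\mathcal H'_{m+1}\simeq\mathcal H_m\times_{\mathcal B_m}Y_{m+1},$$
where $Y_{m+1}$ maps to $\mathcal B_m$ through 4.1.1. The inverse takes $\tilde{\mathcal T}=\tilde{\mathcal E}\times_{\mathcal E}\mathcal T$, which is of type $\mathcal O^{m+1}$. The divisor is unchanged.

We compute the sheaf on $[K^m/G_m]\times\mathrm{Div}^1$ attached to $\mathsf R_{m+1}(A)$. By (F4), base change and the projection formula, it is the $!$-pushforward of $A\otimes\mathcal L[m]$ from $\mathcal H_m^+\times_{\mathcal B_m}Y_{m+1}$. Here $\mathcal L$ is defined by $\psi$ and by the pullback of the extension $\tilde{\mathcal T}$ along $t$.

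That extension is also the pullback of $\tilde{\mathcal E}$ along $\alpha(t)$. So $\mathcal L$ is the pullback of $\mathcal L_\psi$. Pushing forward first to $\mathcal H_m^+$, we obtain $\alpha^*\mathcal Fj_!^\vee A[m-1]$. We conclude by 4.1.2. ∎

By (4) we get $\Phi\mathsf R_{m+1}=\mathsf R_m$ and $\Psi\mathsf R_{m+1}|_{P_m}=\mathsf R_mJ_m$. Hence, for $S=\{m_1>\dots>m_r\}$,
$$\mathrm{Wh}_S\,\mathsf R_d\simeq J_{m_r}\circ\dots\circ J_{m_1}.\tag{5}$$
In particular $\mathrm{Wh}_\emptyset C_d(\rho)=\mathbb W\rho$.

## 5. Proof of 3.1.1 and 3.1.2

### 5.1. Passage to lattices

Representations of $W$ of finite length are finite over $\Lambda$, and $\mathbb W$ preserves length. For a lattice $\rho$, put $\mathbb W\rho=\varprojlim\mathbb W(\rho/\lambda^n)$. By exactness it is free of finite rank.

The cohomology of $I_m$ consists of the invariants in degree $0$ and a twist of the coinvariants in degree $1$. So $J_m$ preserves finiteness of length. By (5) and 1.1.1(a), each $H^i_d(\rho/\lambda)$ has finite length over $G_d$.

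Now consider the exact sequences
$$0\to H^i_d(\rho)/\lambda^n\to H^i_d(\rho/\lambda^n)\to H^{i+1}_d(\rho)[\lambda^n]\to0 .\tag{6}$$
With Nakayama's lemma, the case $n=1$ shows that the admissible module $H^i_d(\rho)$ is finitely generated over $\Lambda[G_d]$. By 1.1.1(b) and (6),
$$\mathrm{Wh}_SH^i_d(\rho)=\varprojlim_n\mathrm{Wh}_SH_d^i(\rho/\lambda^n).\tag{7}$$
Take $S=\emptyset$ and $i=0$. Then Theorem 2.1.1 gives $(\mathbb W\rho)_L\simeq\sigma_{\rho_L}$ when $\rho_L$ is irreducible.

### 5.2. The image of $\mathbb W$

We prove 3.1.1 in three steps.

*Lattices.* If $\rho$ is a lattice, the constituents of $(\mathbb W\rho)_L$ have dimension dividing $d$. So $f_d$ kills $\mathbb W\rho$.

Conversely, let $\sigma$ be a lattice killed by $f_d$. Its constituents have dimension dividing $d$. Hence $\lambda^n\mathbb W\rho_1\subset\sigma\subset\mathbb W\rho_1$ for some lattice $\rho_1$ and some $n$. As $\mathcal R_d$ is stable under subobjects, $\sigma=\mathbb W\rho$ for a sublattice $\rho$ of $\rho_1$.

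*Finite length.* A $\Lambda_n$-representation of $D_d^\times$ of finite length is a quotient of a power of $\Lambda[D_d^\times/U]/(P(\varpi))$. Here $U$ is open normal pro-$p$, and $P$ is monic with unit constant term. After changing $P$ modulo $\lambda^n$ we may assume it separable over $L$, and this module is then a lattice.

The same argument applies to $(R/f_d)\rtimes\mathbb Z$, with a central power of $\phi$ in place of $\varpi$. It shows that a representation of $W$ of finite length killed by $f_d$ is a quotient of a lattice killed by $f_d$. So, in finite length, belonging to $\mathcal R_d$ is equivalent to being killed by $f_d$.

*General case.* We may assume that the $\Lambda_n$-representation $\sigma$ is finitely generated. It is then a finite module over a ring $\Lambda_n[z^{\pm1}]$, where $z$ is a power of Frobenius acting centrally. By Krull's theorem, its subrepresentations of finite colength intersect in $0$.

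If $\sigma\in\mathcal R_d$, then $f_d\sigma$ maps to zero in every quotient of finite length, so $f_d\sigma=0$. Conversely suppose $f_d\sigma=0$. The kernel of the map from $\sigma$ to its $I_d$-coinvariants maps to zero in every such quotient, so $\sigma\in\mathcal R_d$. ∎

### 5.3. The Koszul formula

By 5.2, $J_m$ is the right derived functor of $\sigma\mapsto\ker(f_m|\sigma)$. The operator $f_m$ is surjective on injective representations. Indeed, it is either a unit, or its cokernel is the $H^1$ of an open subgroup $\ell^a\mathbb Z_\ell$ of $\mathbb Z_\ell\rtimes\mathbb Z$.

The terms of $\mathrm{Kos}_{\{m\}}$ are exact functors. Therefore $J_m\simeq\mathrm{Kos}_{\{m\}}$, compatibly in $n$, and the counit is the projection onto the term of degree zero. Formula (5) becomes
$$\mathrm{Wh}_S\mathsf R_d(A)\simeq\mathrm{Kos}_S(A)\qquad\text{for all }A\in D^+(W).\tag{8}$$
Together with (7), this proves 3.1.2. ∎

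### 5.4. Absence of torsion in the tower

For $\beta\in\Lambda^\times$, consider the lattice $\mathcal P=\Lambda[D_d^\times/U]/(\varpi-\beta)$. The element $\varpi$ translates the components of the tower, so $\varpi-\beta$ is injective on its compactly supported cohomology. Hence
$$H^i_d(\mathcal P)=H_c^{d-1+i}(\mathcal M_d,\Lambda)\otimes_{D_d^\times}\mathcal P .$$

**5.4.1. Proposition.** — *Each component $M_\theta$ of $\mathbb W\mathcal P$ is free over $R/f_d$, and $H^i_d(\mathcal P)$ is torsion free.*

*Proof.* We may assume $g_\theta\mid d$. Then $R/f_d=\Lambda[\mu]$ for a finite cyclic $\ell$-group $\mu$.

The representation $k[D_d^\times/U]$ is projective. By 3.1.1, the $\theta$-component of its image under $\mathbb W$ is projective over $k[\mu\rtimes\mathbb Z]$, hence over $k[\mu]$. The module $M_\theta/\lambda$ is the cokernel of an injective endomorphism of this component. As $k[\mu]$ is local and self-injective, $M_\theta/\lambda$ is free over $k[\mu]$. Since $M_\theta$ is free over $\Lambda$, it is free over $\Lambda[\mu]$.

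By (2),
$$H^i\mathrm{Kos}_S(R/f_d)\simeq\bigl(R/(f_d,\ f_m:m\in S)\bigr)^{\binom{|S|}{i}} .\tag{9}$$
This module is torsion free, because the ideal is $R$ or of the form $(\tau^{\ell^a}-1)$. By 3.1.2, every $\mathrm{Wh}_S$ kills the torsion of $H^i_d(\mathcal P)$. We conclude by 1.1.1(a). ∎

## 6. Proof of 3.2.1 and 3.2.2

In 6.1 and 6.2, $\rho$ is a lattice in an irreducible representation, $\sigma=\mathbb W\rho$, and $S\subset g\mathbb Z$. Fix an isomorphism $H^i_d(\rho)_L\simeq\Pi_i\otimes\sigma_L(-i)$. By (3) and Schur's lemma, the isomorphism of 3.1.2 has the form $\Xi^{\rm geo}_S\otimes\mathrm{id}$ for an isomorphism
$$\Xi^{\rm geo}_S:\mathrm{Wh}_S\Pi_i\xrightarrow{\ \sim\ }{\textstyle\bigwedge^i}L^S .$$

### 6.1. Asymptotics

**6.1.1. Lemma.** — *Let $m\in S$ and $T=S\setminus\{m\}$. Under $\Xi^{\rm geo}$, the map $\kappa_m$ is the projection $p_m$ which kills the basis vectors involving $e_m$.*

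*Proof.* We first work over $\Lambda_n$. Let $B\in D^+(Y_m)$ and $\rho'=R\Gamma(I_m,B)$. The adjunction map $\mathrm{pr}^*\rho'\to Rj_*B$ is an isomorphism on the zero section, and is the counit $J_mB\to B$ on $Y_m$. Applying $H^i\mathsf T_m$ gives a map of sheaves on $K^m$,
$$C_c^\infty(K^m)\otimes H^iC_m(\rho')\longrightarrow H^i\mathsf T_m(Rj_*B).$$
It is bijective on the stalk at $0$. On the stalk at $\varepsilon_1$ it is induced by the counit.

A section $v$ of the target therefore comes, near $0$, from a constant section of the source. For small $c$, the same holds for $a_m(c)v$ on a neighbourhood of $0$ containing $\varepsilon_1$. So the value of $a_m(c)v$ at $\varepsilon_1$ is the image under the counit of its value at $0$.

Apply this at step $m$ in the derivation of (5). For $v\in H^i_d(\rho)$ and $c$ small, depending on $v$ and $n$, we get
$$[a_m(c)v]_T\equiv p_m[a_m(c)v]_S\pmod{\lambda^n}.$$
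Take finitely many $v$ whose classes generate $\mathrm{Wh}_SH^i_d(\rho)$. The classes of the $a_m(c)v$ also generate it. Hence $\kappa_m-p_m$ maps this lattice into $\lambda^n\mathrm{Wh}_TH^i_d(\rho)$ for every $n$, and is zero. ∎

Thus $\Xi_S^{\rm geo}$ is the map $\Xi_S$ of 3.2 attached to the forms $\xi_T=\Xi_T^{\rm geo}$ with $|T|=i$.

### 6.2. A connecting homomorphism

Let $\tilde\sigma=\sigma\otimes\Lambda[z]/(z^2)$, where $\tau$ acts on the second factor by $1+z$, and $\phi$ by $z\mapsto q_\theta z$. It is an extension of $\sigma$ by $\sigma(1)$, and its reductions modulo $\lambda^n$ are smooth. For $g\mid m$, the operator $f_m$ acts on it as $(q_\pi^{m/g}-1)z$.

Write $\sigma(1)=\mathbb W\rho^+$. The lattice $\rho^+$ has cuspidal datum $\pi\nu^{-1}$. The functor $\mathsf R_d$ is defined on all of $D^+(W)$, so we may apply it to $\tilde\sigma/\lambda^n$. We obtain a $P_d\times W$-equivariant connecting map
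$$\delta:H^i_d(\rho/\lambda^n)\longrightarrow H_d^{i+1}(\rho^+/\lambda^n).$$
By (8),
$$\mathrm{Wh}_S(\delta)=\pm(q_\pi-1)\,\omega_S\wedge{}.\tag{10}$$

*Proof of 3.2.1.* After an unramified twist we may assume $\pi$ integral. Let $|S|=i+1$. Since (10) holds for all $n$, the map
$$\omega_S\wedge\Xi_S^{\rm geo}:\mathrm{Wh}_S\Pi_i(\pi,s)\longrightarrow\mathrm{Wh}_S\Pi_{i+1}(\pi\nu^{-1},s)$$
commutes with the $a_m(c)$ for $m\in S$. Its target is a line. By (1), and labelling the letters relative to $\pi$, the letters after the cut $m$ on this line start at
$$\#\{m'\in S:m'\ge m\}-1=j_{S\setminus\{\max S\}}(m).$$
So its character is $\chi_{S\setminus\{\max S\}}$, and the geometric forms are normalized.

For uniqueness, Lemma 6.1.1 shows that the forms $\xi_{S\setminus\{m\}}\circ\kappa_m$, for $m\in S$, are a basis of the dual of $\mathrm{Wh}_S\Pi_i$. The required eigenform is unique up to a scalar, and each $[m/g]$ is nonzero. So the condition for $S$ fixes the mutual ratios of the $\xi_{S\setminus\{m\}}$. Any two subsets of size $i$ are joined by exchanging one element at a time, which proves uniqueness. ∎

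### 6.3. End of the proof of 3.2.2

Fix the isomorphism of 2.1.1 for each irreducible representation, and scale it so that $\Xi^{\rm geo}_S=\Xi_S$. By semisimplicity we get an isomorphism $H^i_d(\rho)_L\simeq\mathsf H^i(\sigma)$, natural in the lattice $\rho$. The isomorphism of 3.1.2 is also natural, so it is given by $\Xi_S$ for every $\rho$.

Let $X=H^i_d(\rho)_{\rm tf}$, and let $X'$ be the right-hand side of 3.2.2. By 3.1.2, $\Xi_S$ identifies $\mathrm{Wh}_SX$ with $H^i\mathrm{Kos}_S(\sigma)_{\rm tf}$. So $X\subset X'$.

The module $X'$ is stable under $G_d$. By exactness, $\mathrm{Wh}_SX'$ is its image in $\mathrm{Wh}_S\mathsf H^i(\sigma)$, and this image lies in $\mathrm{Wh}_SX$ by definition. Hence $X'/X=0$ by 1.1.1(a). The last assertion of the theorem is 5.4.1. ∎

## 7. Study of the isotypic components

Fix $g$. Call a representation of a mirabolic or general linear group *pure* if $\mathrm{Wh}_S$ kills it for all $S\not\subset g\mathbb Z$. Call it *negligible* if $\mathrm{Wh}_S$ kills it for all $S\subset g\mathbb Z$.

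These are Serre subcategories whose intersection is zero. So the pure representations form a full subcategory of the quotient by the negligible ones. Exactness of a sequence of pure representations can be tested in that quotient.

Let $\sigma$ be a lattice in an irreducible representation of $W$ of dimension $g$. For $s\ge1$, write $\sigma=\mathbb W\rho_s$ with $\rho_s$ a lattice of $D_{sg}^\times$, and put
$$X^i_s(\sigma)=H^i_{sg}(\rho_s)_{\rm tf},\qquad\bar X^i_s(\sigma)=X^i_s(\sigma)/\lambda .$$
By (3), $X^i_s(\sigma)$ is pure and the torsion of $H^i_{sg}(\rho_s)$ is negligible. By (6), $X_s^i(\sigma)/\lambda^n$ and $H^i_{sg}(\rho_s/\lambda^n)$ are isomorphic in the quotient category.

### 7.1. The lattice $\mathcal A_i$

**7.1.1. Lemma.** — *Let $s\ge2$ and $m=(s-1)g$. Up to twists by powers of $|\det|$, there is an exact sequence of representations of $P_{m+1}$*
$$0\to C_c^\infty(K^m)\otimes\bar X^i_{s-1}(\sigma)\to\Phi^{g-1}\bar X^i_s(\sigma)\to\bar X_{s-1}^{i-1}(\sigma(-1))\to0,$$
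*where the last term is regarded as a sheaf supported at $0$.*

*Proof.* Put $\bar\rho=\rho_{s-1}/\lambda$. On $\mathcal V_m$ there is a triangle
$$\mathrm{pr}^*\bar\rho\to Rj_*j^*\mathrm{pr}^*\bar\rho\to\iota_*H^1(I_m,\bar\rho)[-1],$$
and $\mathbb WH^1(I_m,\bar\rho)=\sigma(-1)/\lambda$ by 5.3. Apply $H^i\mathsf T_m$, and use (4) and 4.2.1. This gives the stated sequence in the quotient category, exact in the middle.

For $S\subset g\mathbb Z$, formula (3) gives the dimensions of the three Whittaker modules. After division by $g$ they are:

- $\binom{|S|-1}{i},\ \binom{|S|}{i},\ \binom{|S|-1}{i-1}$ if $m\in S$;
- $\binom{|S|}{i},\ \binom{|S|}{i},\ 0$ if $m\notin S$.

In both cases they add up, so the sequence is short exact in the quotient. Its three terms are pure, and the lemma follows. ∎

**7.1.2. Proposition.** — *Every nonzero $P_{sg}$-subrepresentation $V$ of $\bar X^i_s(\sigma)$ satisfies $\mathrm{Wh}_{S_i}V\neq0$.*

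The proof is modelled on the homogeneity arguments of [Z].

*Proof.* We use induction on $s$, for all $\sigma$ at once. For $s=1$ the assertion follows from purity.

Let $s\ge2$, $d=sg$ and $m=d-g$. Write $A$ and $B$ for the left and right terms of 7.1.1, and put $V'=\Phi^{g-1}V$. For $S\subset g\mathbb Z$ we have $\mathrm{Wh}_SV'=\mathrm{Wh}_SV$. So $V'\ne0$ by purity.

*First case: $V'\cap A\neq0$.* Then $i\le s-2$. A nonzero locally constant function on $K^m$ does not vanish identically away from $0$. So $\Phi(V'\cap A)$ is a nonzero $P_m$-subrepresentation of $\bar X^i_{s-1}(\sigma)$. Since $m\notin S_i$, the induction hypothesis gives the result.

*Second case: $V'\cap A=0$.* Then $V'$ embeds in $B$. Hence $i\ge1$ and
$$\Phi^gV=0.\tag{11}$$
If $i=s-1$, then $S_i=S_{i-1}\cup\{m\}$, and the induction hypothesis for $B$ gives the result. Suppose now that $1\le i\le s-2$. We contradict (11) in three steps.

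Let $\eta:\bar X^i_s(\sigma)\to B$ be the natural linear map. Let $Q$ be the standard parabolic subgroup with Levi factor $G_g\times G_m$. The map $\eta$ is invariant under the unipotent radical of $Q$, and equivariant for $G_m$ up to a character.

(i) *The kernel of $\eta$ contains no nonzero $G_d$-subrepresentation.* Suppose $N$ is one. Then $\Phi^{g-1}N\subset A$, so $\mathrm{Wh}_{S_i}N\ne0$ by the first case. The set $S'=S_{i-1}\cup\{m\}$ has the same blocks as $S_i$, in another order. So $\mathrm{Wh}_{S'}N\neq0$ by 1.1.1(c). But $\mathrm{Wh}_{S'}A=\mathrm{Wh}_{S_{i-1}}\bar X^i_{s-1}(\sigma)$, which is zero by (3).

(ii) Let $w$ be the permutation matrix with $w\,\mathrm{diag}(y,x)\,w^{-1}=\mathrm{diag}(x,y)$ for $x\in G_g$ and $y\in G_m$. The orbit $Qw\varepsilon_1=K^d\setminus K^g$ is dense, so $QwP_d$ is dense in $G_d$.

For $0\ne v\in V$, the locally constant function $\gamma\mapsto\eta(\gamma v)$ is nonzero by (i). It is therefore nonzero on $QwP_d$. Hence, for some $x\in G_g$, the map $\eta'=\eta(xw\,\cdot)$ is nonzero on $V$.

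Up to a character, $\eta'$ is equivariant for $\mathrm{diag}(P_m,1_g)$. It is invariant under the unipotent subgroup $\bar N\subset P_d$ whose entries lie in rows $m+1,\dots,d$ and columns $2,\dots,m$.

By induction, $\mathrm{Wh}_{S_{i-1}}\eta'(V)\neq0$. The first block of $S_{i-1}$ has size $m-(i-1)g\ge2g$, so $\Phi^g\eta'(V)\ne0$. It follows that $\Phi^g(V_{\bar N})\ne0$, where the coinvariants $V_{\bar N}$ are regarded as a representation of $P_m$.

(iii) Let $\bar N'\subset\bar N$ be the subgroup with second column zero. We claim that $\Phi(V_{\bar N})\simeq(\Phi V)_{\bar N'}$, up to a character.

Regard $V$ as a sheaf on $K^{d-1}$, with coordinates $t_2,\dots,t_d$. Then $\Phi(V_{\bar N})$ is the space of $\bar N$-coinvariants of the compactly supported sections over the affine subspace
$$t_2=1,\qquad t_3=\dots=t_m=0 .$$
The group $\bar N$ acts transitively on this subspace, and the stabilizer of $(1,0,\dots,0)$ is $\bar N'$. The sections are thus compactly induced from the stalk $\Phi V$, which proves the claim.

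The subgroup $\bar N'$ plays the same role for $(d-1,m-1)$ as $\bar N$ does for $(d,m)$. Since $m>g$, we may apply the claim $g$ times. By (ii) we get $\Phi^gV\ne0$, contradicting (11). ∎

*Proof of 3.3.1(1).* Put $X=X^i_s(\sigma)$. We have $\mathrm{Wh}_{S_i}X=\sigma(-i)$, so $X\subset\mathcal A_i\otimes\sigma(-i)$. If the inclusion were strict, there would be $v\in X\setminus\lambda X$ with $[\gamma v]_{S_i}\equiv0\bmod\lambda$ for all $\gamma$. Its image would generate a nonzero subrepresentation of $X/\lambda$ killed by $\mathrm{Wh}_{S_i}$. This contradicts 7.1.2. ∎

### 7.2. The lattice $\mathcal A_i'$

*Proof of 3.3.1(2).* Let $\beta$ be the scalar by which $\varpi$ acts on $\rho$, and let $\mathcal P$ be as in 5.4, with $U$ acting trivially on $\rho$. Choose a presentation
$$\mathcal P^{a'}\to\mathcal P^a\to\rho\to0 .$$
The natural map $H_c^{d-1+i}(\mathcal M_d,\Lambda)\otimes_{D_d^\times}\rho\to X=X^i_s(\sigma)$ is an isomorphism over $L$. So the torsion-free quotient of its source is the image $Z$ of $H^i_d(\mathcal P^a)$ in $X$. We claim that for $S\subset g\mathbb Z$,
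$$\mathrm{Wh}_SZ=\bigl\{x\in{\textstyle\bigwedge^i}\Lambda^S\otimes\sigma(-i)\ :\ \omega_S\wedge x\equiv0\bmod[s]\bigr\}.\tag{12}$$

The left side is the image of the cycles of $\mathrm{Kos}_S(\mathbb W\mathcal P^a)$. The module $\mathbb W\mathcal P^a$ is free over $R/f_d$ and surjects onto $\sigma$. The case $S=\emptyset$ is clear, so let $S\ne\emptyset$.

For $g\mid m$ put $r_m=f_m/f_g$. It is a sum of $[m/g]$ powers of $\tau^{q_\pi-1}$, so $r_m\equiv[m/g]\bmod f_g$. Choose $m_0\in S$ such that $r_{m_0}$ divides every $r_m$ with $m\in S$. Write $\sum r_me_m=r_{m_0}e'$, where $e'$ belongs to a basis of $R^S$.

In this basis, being a cycle over $R/f_d$ means that the coordinates not involving $e'$ lie in the ideal $(r_d:r_{m_0})$. This ideal is $R$ if $r_d\mid r_{m_0}$, and is generated by $r_d/r_{m_0}$ otherwise. Modulo $f_g$, these two cases become $[s]\mid[m_0/g]$ and the ideal generated by $[s]/[m_0/g]$. This is exactly the condition on the right of (12), which proves the claim.

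Put $c=q_\pi^s-1=(q_\pi-1)[s]$. If $c$ is a unit, then (12) gives $Z=X$, as required. Otherwise $f_d$ kills $\tilde\sigma/c$, so this extension comes from $D_d^\times$ by 3.1.1. The map $\delta$ of 6.2 is therefore $G_d$-equivariant modulo $c$. Passing through the quotient category, it gives a $G_d$-map
$$X\longrightarrow X^{i+1}_s(\sigma(1))/c .$$
By (10) and (12), its kernel has the same image as $Z$ in every $\mathrm{Wh}_SX$. By 1.1.1(a), applied inside their sum, the kernel equals $Z$.

If $i=s-1$, the target is zero and $Z=X$. Let $i\le s-2$ and $S=S_{i+1}$. By part (1), a vector $v'$ of the target is zero exactly when $[\gamma v']_S=0$ for all $\gamma$. Hence
$$Z=\{v\in X:\ \omega_S\wedge\Xi_S(\gamma v)\equiv0\bmod[s]\ \text{ for all }\gamma\}.$$
By 3.2.1, the form $\omega_S\wedge\Xi_S$ is a multiple of $\xi'$. It maps $\mathcal A_i$ onto $\Lambda$, because $\Xi_S(\mathcal A_i)=\bigwedge^i\Lambda^S$ and the coefficient of $e_g$ in $\omega_S$ is $1$. Thus $Z=\mathcal A_i'\otimes\sigma(-i)$. ∎

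### 7.3. Torsion and reduction modulo $\ell$

*Proof of 3.3.1(3).* By 3.1.1 and 1.3, $\rho/\lambda$ is irreducible exactly when $g=g_\theta$.

Suppose $g=g_\theta$. Then each $f_m$ acts on $\sigma$ as $0$ or $1$. So $H^i_d(\rho)$ is torsion free, by 3.1.2 and 1.1.1(a). Next, the presentation in 7.2 and Proposition 5.4.1 give
$$\mathrm{Wh}_S\bigl(H_c^{d-1+i}(\mathcal M_d,\Lambda)\otimes_{D_d^\times}\rho\bigr)\simeq\sigma\otimes_RH^i\mathrm{Kos}_S(R/f_d).$$
By (9) this is zero or a sum of copies of $\sigma$. So the second module is torsion free as well.

Suppose $g>g_\theta$. The group $H^0\mathrm{Kos}_S(\sigma)$ is torsion free, and $\mathrm{Kos}_S(\sigma)$ is acyclic unless $S\subset g_\theta\mathbb Z$. So torsion can occur only for $1\le i\le d/g_\theta-1$.

Take for $S$ the set of all multiples of $g_\theta$ below $d$. Then (2) gives
$$H^i\mathrm{Kos}_S(\sigma)\simeq(\sigma/f_{g_\theta}\sigma)^{\binom{|S|-1}{i-1}} .$$
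The operator $f_{g_\theta}$ is injective on $\sigma$ and lies in the maximal ideal of $R$. So this module is nonzero and torsion throughout the stated range. ∎

*Proof of 3.3.2.* The irreducible representation $\mathbb W\bar\rho$ is given by some $\theta$ with $g_\theta\mid d$ and by a character of $\mathbb Z$. Lifting this character and applying 3.1.1 shows that $\bar\rho$ lifts to a lattice $\rho$.

For any such lift, the first formula of Theorem 1 follows from 3.3.1 and (6). The second follows from 3.3.1, because $H_c^\bullet(\mathcal M_d,k)=H_c^\bullet(\mathcal M_d,\Lambda)/\lambda$ by 5.4.1. Finally, $\mathrm{Wh}_{S_i}\bar{\mathcal A}_i$ is a line. By 7.1.2, two nonzero subrepresentations of $\bar{\mathcal A}_i$ cannot be in direct sum. ∎

## 8. Complements

**8.1.** — For the trivial representation, $H^i_d(\Lambda)$ is the compactly supported cohomology of Drinfeld's space, whose lattices are known from [SS]. Part (2) of 3.3.1 gives
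$$H^{d-1+i}_c(\mathcal M_d,\Lambda)_{D_d^\times}\simeq\mathcal A_i'(-i).$$
By (12), the inclusion $\mathcal A_i'\subset\mathcal A_i$ is always bijective on $\mathrm{Wh}_{S_i}$. It is strict exactly when $i<d-1$ and $\ell$ divides $1+q+\dots+q^{d-1}$. In that case the two lattices are not homothetic.

**8.2.** — The groups $\mathcal U^{d,i}$ of [B1] are defined without supports. Since there is no torsion, Poincaré duality identifies their integral versions, up to a Tate twist, with the smooth duals of the groups $H_c^{2d-2-i}$ studied here. So 3.3.1(2) also determines their integral isotypic components.

**8.3.** — We have determined the cohomology groups of $R\Gamma_c(\mathcal M_d/\varpi^{\mathbb Z},\Lambda)$ and its Whittaker complexes modulo every power of $\ell$. We have not determined the complex itself in the derived category of $G_d$-modules. The argument uses degree one in Lemma 4.1.1, and does not apply as it stands to other Rapoport–Zink towers.
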